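\documentclass[letterpaper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Schr\"odinger equation on rational polygons]{Multiple diffraction and the failure of Strichartz estimates for the Schr\"odinger equation on rational polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a single diffracting corner changes the Strichartz theory of a rational polygon. On every non-integrable rational polygon, and on every translation surface of genus at least two, the lossless estimates at frequency $N$ fail on time intervals much longer than $N^{-2/3}$. This property distinguishes these polygons from the integrable ones. On non-integrable lattice polygons and on all L-shaped domains the loss is a positive power of $N$, so Bourgain's estimate for the torus is false there. The counterexamples are wave packets confined to periodic cylinders by repeated diffraction.
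\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

This paper concerns the initial value problem
\begin{equation}
(D_t-\Delta)u=0, \qquad u(0)=f,
\end{equation}
on a planar polygon $\Omega$, where $\Delta\geqslant0$ is the Dirichlet or the Neumann Laplacian. We assume that $\Omega$ is \emph{rational}: the linear parts of the reflections in its sides generate a finite group. We call $\Omega$ \emph{integrable} if each of its angles has the form $\pi/m$. The integrable polygons are the rectangles, the equilateral triangle, and the right triangles with an angle $\pi/4$ or $\pi/6$. Every other polygon has a corner which diffracts.

For $2<p<\infty$ and $\frac2p+\frac2q=1$, the Strichartz constant at frequency $N$ and time $\tau$ is
\begin{equation}
S_p(N,\tau)=\sup\left\{\|e^{it\Delta}f\|_{L^p([0,\tau];L^q)} \;;\; \|f\|_{L^2}=1,\ f=\mathbf 1_{[0,N^2]}(\Delta)f\right\}.
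\end{equation}
Ford \cite{For} showed that the diffracted wave on one flat cone does no harm: the Euclidean estimates hold there for every cone angle. Blair, Ford, Herr, and Marzuola \cite{BFHM} deduced that $S_p(N,1)\lesssim N^{1/p}$ on every polygon. They suggested in \cite[Remark 1.3]{BFHM} that this loss is an artifact of the method. On integrable polygons, which unfold to tori, the theorems of Bourgain \cite{Bou} and Bourgain and Demeter \cite{BD} indeed give
\begin{equation}\label{eq:bourgain}
S_4(N,1)\lesssim_\varepsilon N^\varepsilon\qquad\text{for all }\varepsilon>0 .
\end{equation}

We prove that repeated diffraction causes a real loss. On \emph{every} non-integrable rational polygon, and for every $p$,
\begin{equation}\label{eq:intro1}
\limsup_{N\to\infty}S_p\big(N,\omega(N)N^{-2/3}\big)=\infty\qquad\text{whenever }\omega(N)\to\infty .
\end{equation}
On a torus $S_4(N,N^{-0.63})$ is bounded, so \eqref{eq:intro1} characterizes non-integrability. If the unfolding of $\Omega$ is a lattice (Veech) surface or has only one cone point, we prove more: for each $\varepsilon>0$ there is $s>0$ such that
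\begin{equation}\label{eq:intro2}
S_p\big(N,N^{\varepsilon-2/3}\big)\geqslant N^{s/p}\qquad\text{for arbitrarily large }N .
\end{equation}
Thus a lattice polygon satisfies \eqref{eq:bourgain} if and only if it is integrable. In particular, \eqref{eq:bourgain} fails on every regular $n$-gon with $n\geqslant5$, on every polyomino other than a rectangle, and on every L-shaped domain, whatever its side lengths. Our exponent $s$ is very small. We do not prove a power loss for the remaining rational polygons, and we do not treat irrational ones.

The mechanism is the following. A cylinder of periodic trajectories is bounded by two rows of cone points, and at grazing incidence such a row can act as a Dirichlet wall. A packet running along a cylinder of width $w$ then keeps its width for a time much longer than $w^2$, which violates the Euclidean estimate. The difficulty is that on a compact surface the radiation leaking through the walls returns, and it may resonate with the packet. The packet passes an unbounded number of cone points on the interface of the geometric and diffractive fronts, so we do not attempt a parametrix. We introduce an auxiliary constant vector potential and exclude resonances by averaging over it. We then remove the potential by an approximate gauge transformation. The error that this creates at the cone points has small rank, and it therefore spares most cylinders in a large family.

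The reflection of grazing waves by rows of corners was found by Bogomolny and Schmit \cite{BS}, \cite{Bog}, who used it to explain the ``superscars'' in their computations of eigenfunctions. It is the main idea that we borrow. The averaging step is a version of Kato smoothing \cite{Kat}. A loss in smooth convex domains, due to gallery modes, was exhibited by Ivanovici \cite{Iva}. In the positive direction, see \cite{BGT1} for closed manifolds, \cite{BMW} for exterior polygonal domains, and \cite{HK}, \cite{Qui} for lossless estimates on tori over short times.

We proceed as follows. Section \ref{sec:ts} collects what we need about translation surfaces. In Section \ref{sec:modes} we give a condition under which a Dirichlet mode of a cylinder is nearly stationary for most potentials, and in Section \ref{sec:walls} we verify this condition. Section \ref{sec:packets} removes the potential and builds the packets. The main theorem and its consequences are stated and proved in Section \ref{sec:strichartz}.

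\section{Translation surfaces}\label{sec:ts}

Let $X$ be a closed translation surface of genus $g\geqslant2$ and area one. Its set $\Sigma$ of cone points is finite, and each has angle $2\pi\rho$ with $\rho\geqslant2$ an integer. Write $D=-i\partial$ in the flat charts. The components of $D$ are symmetric on $H^1(X)$, because $C_c^\infty(X\setminus\Sigma)$ is dense. For a bounded real one-form $A$, let $\Delta_A$ be the operator of the form $\|(D+A)v\|^2$ on $H^1(X)$. Thus $\Delta=\Delta_0$ is the Friedrichs Laplacian. Unmarked norms of functions are $L^2$ norms, and implicit constants may depend on $X$.

A rational polygon $\Omega$ unfolds to a translation surface $X$, and $\Omega=X/G$ for a finite group $G$ of isometries with distinct derivatives. Neumann and Dirichlet solutions on $\Omega$ correspond to solutions on $X$ which transform under $G$ by the trivial character and by the determinant, respectively. The genus is at least two exactly when $\Omega$ is not integrable.

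A \emph{saddle connection} is a straight segment between cone points, and $\sys X$ is the length of the shortest one. A \emph{cylinder} is a maximal annulus of parallel closed geodesics. The surfaces of genus $g$ and area one with $\sys\geqslant c$ form a compact set. On this set we have the following uniform bounds for $R\geqslant C$ \cite{Mas}, \cite{EM}, \cite{Vor}: there are at most $CR^2$ saddle connections of length at most $R$, and the areas of the cylinders of circumference at most $R$ add up to at least $R^2/C$.

Given a direction $\theta$ and $T\geqslant1$, let $(s,r)$ be orthonormal coordinates on $X$ along and across $\theta$. We write $X(\theta,T)$ for the same surface with coordinates $(x,y)=(s/T,Tr)$. The line of slope $\sigma$ on $X(\theta,T)$ has direction $\theta_\sigma=\theta+\vartheta$ on $X$, where $\tan\vartheta=\sigma T^{-2}$. The coordinates of $X(\theta_\sigma,ST)$ are
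\begin{equation}\label{eq:shear}
x'=S^{-1}(x+\sigma T^{-4}y)\cos\vartheta,\qquad y'=S(y-\sigma x)\cos\vartheta .
\end{equation}
For a path $\gamma$ we put $\hol\gamma=(x_\gamma,y_\gamma)=(\int_\gamma dx,\int_\gamma dy)$.

\begin{lemma}\label{lem:cyl}
Let $Y=X(\theta,T)$ have $\sys Y\gtrsim1$, and let $Q$ be large.
\begin{enumerate}
\item[(a)] For $0<c<1$, the slopes $\sigma$ in a fixed bounded interval for which $\sys X(\theta_\sigma,QT)<c$ have measure $O(c^2)$.
\item[(b)] There is a $Q^{-2}$-separated set of $\gtrsim Q^2$ slopes $\sigma=O(1)$ for which $X(\theta_\sigma,QT)$ has $\sys\gtrsim1$ and contains a horizontal cylinder of circumference and height $\approx1$.
\end{enumerate}
\end{lemma}

\begin{proof}
A saddle connection of $Y$ with holonomy $(x,y)$ can become shorter than $c$ only if $|x|\lesssim cQ$ and $|y-\sigma x|\lesssim c/Q$. Its length is then $\approx|x|$, and $\sigma$ lies in an interval of length $O(c/(Q|x|))$. Summing with the quadratic upper bound gives (a).

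The two quadratic bounds give $\gtrsim Q^2$ cylinders on $Y$ of circumference $\approx Q$ and area $\gtrsim1$. If two of them meet, a closed geodesic of one crosses the other completely, so their angle is $\gtrsim Q^{-2}$. By comparing areas, each arc of directions of length $Q^{-2}$ therefore contains $O(1)$ of them. We discard those in a small fixed arc about the vertical. Changing $\sigma$ by $Q^{-2}$ distorts $X(\theta_\sigma,QT)$ boundedly, so by (a) only $O(c^2Q^2)$ of the remaining slopes give $\sys<c$.
\end{proof}

On $Y=X(\theta,T)$, give $H^1(Y;\R)$ the $L^2$ norm of harmonic forms, and let $\|\gamma\|$ be the dual norm on homology. Then $|x_\gamma|,|y_\gamma|\leqslant\|\gamma\|$. If $\sys Y\gtrsim1$, compactness gives $\|\gamma\|\gtrsim1$ for nonzero integral $\gamma$. Set
\[
|\gamma|=\|\gamma\|+T^4|x_\gamma|,\qquad m(\gamma)=|y_\gamma|+T^4|x_\gamma| .
\]
We say that $Y$ \emph{has a gap of size $H$} if
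\begin{equation}\label{eq:gap}
\gamma\in H_1(Y;\Z),\quad|\gamma|\leqslant H\quad\Longrightarrow\quad m(\gamma)\leqslant H^{-1}.
\end{equation}
It then has a gap of every smaller size.

\begin{lemma}\label{lem:gap}
There is $a=a(g)$ such that, for arbitrarily large $H$, some $Y=X(\theta,T)$ with $H\leqslant T\leqslant H^a$ has $\sys Y\gtrsim1$ and a gap of size $H$.
\end{lemma}

\begin{proof}
Let $n=2g$, and let $W(Y,H)$ be the span of the integral classes with $|\gamma|\leqslant H$. Take $H_0$ large. By Lemma \ref{lem:cyl}(a), choose $Y_0$ with $T=H_0$ and $\sys Y_0\gtrsim1$. Given $Y_j=X(\theta,T)$ and $H_j$, put $H=H_{j+1}=H_j^{1/(n+2)}$. If $Y_j$ has a gap of size $H$, we stop. Otherwise fix a class $\gamma_0$ violating \eqref{eq:gap}.

Let $S=H^n$, and denote quantities on $Y_{j+1}=X(\theta_\sigma,ST)$ by primes. For $\sigma\in[0,1]$, formula \eqref{eq:shear} gives
\[
S^{-1}\|\gamma\|\lesssim\|\gamma\|'\lesssim S\|\gamma\|,\qquad m(\gamma)\lesssim m'(\gamma),\qquad m'(\gamma)\gtrsim S^3|T^4x_\gamma+\sigma y_\gamma| .
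\]
By Lemma \ref{lem:cyl}(a) we can choose $\sigma$ so that $\sys Y_{j+1}\gtrsim1$ and $m'(\gamma_0)\gtrsim S^3m(\gamma_0)\geqslant S^3/H$. Since $|\gamma|\lesssim S|\gamma|'$, we have $W(Y_{j+1},H)\subset W(Y_j,H_j)$.

This inclusion is strict. Otherwise $\gamma_0=\sum c_i\gamma_i$ with independent integral classes satisfying $|\gamma_i|'\leqslant H$. These span a lattice of covolume $\gtrsim1$ for $\|\cdot\|'$, so Cramer's rule gives $|c_i|\lesssim\|\gamma_0\|'H^{n-1}\lesssim SH^n$. Then $S^3/H\lesssim m'(\gamma_0)\lesssim SH^{n+1}$, which is false because $n\geqslant4$. Hence we stop at some $j\leqslant n$, with $H_0\leqslant T\leqslant H_0^3$. We may take $a=3(n+2)^{n+1}$.
\end{proof}

\section{Screened modes}\label{sec:modes}

From now on $K$ is large, $U\geqslant K$, and
\begin{equation}
\delta=K^{-1/30},\qquad N=KU^3 .
\end{equation}
A \emph{channel} is a nonempty family of parallel cylinders $C_e=(\R/\ell\Z)_s\times(0,w_e)_r$ of $X$ with the same circumference $\ell$, together with numbers $\mu$ and $\mu_e$ such that $\mu_ew_e\in\pi\Z$ and $\mu_e\approx\mu\approx1/w_e$. A \emph{mode of index} $(\xi,\beta)\in\frac{2\pi}{\ell}\Z\times\R$ is a function $\varphi$ with $\|\varphi\|=1$ which vanishes off these cylinders and satisfies
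\begin{equation}\label{eq:mode}
\varphi=c_e\,e^{i(\xi s-\beta r)}\sin(\mu_er)\quad\text{on }C_e .
\end{equation}
Put $\nabla_s=D_s-\xi$ and $\nabla_r=D_r+\beta$. Then $\varphi\in H^1(X)$ and $\nabla_s\varphi=0$. We use the norm
\[
\|v\|_1^2=\|\nabla_sv\|^2+\|\nabla_rv\|^2+\mu^2\|v\|^2
\]
on $H^1(X)$, and the dual norm $\|\cdot\|_{-1}$ on $H^{-1}(X)$. If $A=A_s\,ds+A_r\,dr$ is constant, $\beta=A_r$, and $k=\xi+A_s$, then
\begin{equation}\label{eq:Pk}
\Delta_A-k^2=P(k),\qquad\text{where }P(k)=\nabla_s^2+\nabla_r^2+2k\nabla_s .
\end{equation}

The distribution $(\nabla_r^2-\mu^2)\varphi$ contains a single layer on the boundary of the channel, and it is not small. We call $\varphi$ \emph{screened} if it is nearly a derivative along the flow, in the sense that
\begin{equation}\label{eq:screened}
(\nabla_r^2-\mu^2)\varphi=\nabla_s\zeta+f_0,\qquad\|\zeta\|_1\lesssim\delta N\mu,\qquad\|f_0\|_{-1}\lesssim\delta\mu .
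\end{equation}

\begin{proposition}\label{prop:average}
A screened mode satisfies
\[
\frac1N\int_{N/2}^{3N}\big\|\mathbf 1\big(|P(k)-\mu^2|>\delta^{1/2}\mu^2\big)\varphi\big\|^2\,dk\lesssim\delta .
\]
\end{proposition}

\begin{proof}
Let $R(k)=(P(k)+\mu^2-i\mu^2k/N)^{-1}$. We first show that each $f\in H^{-1}$ satisfies
\begin{equation}\label{eq:kato}
\frac1N\int_{N/2}^{3N}\|R(k)f\|^2\,dk\lesssim\mu^{-2}\|f\|_{-1}^2 .
\end{equation}
Consider
\[
L(h)=2\nabla_s+h(\nabla_s^2+\nabla_r^2+\mu^2)-i\mu^2/N\colon H^1\to H^{-1}.
\]
For $\operatorname{Im}h<0$ it is invertible by the Lax--Milgram theorem. For real $h=1/k$ its inverse is $kR(k)$. With $v=L(h)^{-1}f$, the function
\[
F(h)=\operatorname{Im}\langle v,f\rangle=|\operatorname{Im}h|\,\|v\|_1^2+\mu^2N^{-1}\|v\|^2
\]
is nonnegative and harmonic in the lower half-plane, and continuous up to $\R\setminus\{0\}$. At $h=-i/N$ we have $N^{-1}\|v\|_1^2\leqslant F\leqslant\|v\|_1\|f\|_{-1}$, so $F(-i/N)\leqslant N\|f\|_{-1}^2$. This value dominates the Poisson integral of the boundary values. Therefore $\int_{1/(3N)}^{2/N}F(h)\,dh\lesssim\|f\|_{-1}^2$, which is \eqref{eq:kato}.

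Now set $\varphi_k=\varphi-\zeta/(2k)$. Then $\|\varphi_k-\varphi\|\lesssim\delta$ and
\[
(P(k)-\mu^2)\varphi_k=f_0-\frac1{2k}(\nabla_s^2+\nabla_r^2-\mu^2)\zeta .
\]
Applying \eqref{eq:kato} to the two terms, we see that $\|R(k)(P(k)-\mu^2)\varphi_k\|^2$ has mean $O(\delta^2)$. The operator here is a function of $P(k)$ whose modulus is $O(1)$ and is $\gtrsim\min(1,|P(k)-\mu^2|/\mu^2)$. We may thus replace $\varphi_k$ by $\varphi$, and the result follows.
\end{proof}

\section{Diffraction along the walls of a cylinder}\label{sec:walls}

We call a channel \emph{effective} if $U\lesssim\ell,\mu\leqslant KU$ and the following holds. For every $b\geqslant KU$, a proportion $\gtrsim1$ of the pairs
\[
(\xi,\beta)\in\big([N,2N]\cap\tfrac{2\pi}\ell\Z\big)\times[-b,b]
\]
are indices of screened modes. In this section we find effective channels. We work on a surface $Z=X(\theta,U)$ with $\sys Z\gtrsim1$, and all lengths refer to its coordinates $z=(x,y)$.

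\subsection{The value of a function at a cone point}

Let $\alpha=(-U\xi,\beta/U)$ and $\nabla=D+\alpha$, so that $\nabla_x=U\nabla_s$ and $\nabla_y=U^{-1}\nabla_r$. For small $d>0$, we write $O_d(M)$ for any functional
\[
v\mapsto\langle\nabla_xv,\zeta_0\rangle+\langle\nabla_yv,f_1\rangle+\langle v,f_2\rangle
\]
with $\|\zeta_0\|+\|\nabla\zeta_0\|\lesssim Md^{-2}$ and $\|f_1\|+\|f_2\|\lesssim Md^{1/2}$. The \emph{source} of a mode in a horizontal channel is
\[
\Theta(v)=\langle\nabla_yv,\nabla_y\varphi\rangle-(\mu/U)^2\langle v,\varphi\rangle .
\]
Suppose $\mu\gtrsim U$. Taking $\zeta=U^3\zeta_0$ in \eqref{eq:screened}, we see that $\varphi$ is screened if $\Theta=O_d(M)$ with $Md^{1/2}\lesssim\delta$ and $Md^{-2}\lesssim\delta K$. We will use the two choices
\begin{equation}\label{eq:choices}
(d,M)=(\delta^2,1)\qquad\text{and}\qquad(d,M)=(\delta^{12},\delta^{-5}).
\end{equation}

Fix $c_1\gtrsim1$ so small that the neighborhoods $|x|,|y|\leqslant4c_1$ of the cone points are disjoint branched covers of a square. A \emph{station} at $P\in\Sigma$ is a rectangle
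\[
\{c_1<\pm x<2c_1,\ y_0<y<y_0+d\},\qquad|y_0|\leqslant5d,
\]
on one sheet of this neighborhood. To it we attach the functional $\int\rho\,e^{i\alpha\cdot z}v\,dz$. Here $z=0$ at $P$, and $\rho$ is the translate supported in the station of $\rho_1(x)d^{-1}\rho_2(y/d)$, for fixed bump functions $\rho_1,\rho_2$ of integral one.

A vertical translation by $O(d)$ changes $\rho$ by the $y$-derivative of a function of norm $O(d^{1/2})$. A horizontal translation by $O(1/d)$ changes it by the $x$-derivative of a function of $H^1$ norm $O(d^{-2})$. Since $D(e^{i\alpha\cdot z}v)=e^{i\alpha\cdot z}\nabla v$, either move changes the functional by $O_d(1)$, provided the swept region avoids $\Sigma$ and has bounded overlap. Any two stations at $P$ are joined by boundedly many such moves. They therefore define one functional $\Phi_P$, modulo $O_d(1)$. If a station at $P$ slides horizontally in this way to a station at $P'$, and $\gamma$ is the corresponding path from $P$ to $P'$, then
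\begin{equation}\label{eq:slide}
\Phi_P=e^{i\alpha\cdot\hol\gamma}\,\Phi_{P'}+O_d(1).
\end{equation}
In particular, if a closed path $\gamma$ through $P$ consists of boundedly many such slides, then
\begin{equation}\label{eq:vanish}
|e^{i\alpha\cdot\hol\gamma}-1|\gtrsim1\quad\Longrightarrow\quad\Phi_P=O_d(1).
\end{equation}

Next take a cylinder of the channel, with circumference $\ell_0=\ell/U\lesssim1/d$ and height at least $d$. Let $P$ lie on one of its boundary circles, and put $z=0$ there. Then
\begin{equation}\label{eq:wall}
\int_0^{\ell_0}e^{i\alpha\cdot z}v\big|_{y=0}\,dx=\ell_0\,\Phi_P(v)+O_d(\ell_0).
\end{equation}
To see this, first replace the restriction to $y=0$ by an average over the adjacent layer of height $d$. Then integrate by parts in $x$, using that $1-\ell_0\rho_1$ has a periodic primitive of size $O(\ell_0)$. Finally, integration by parts in $y$ shows that $\Theta$ is a sum of the boundary integrals \eqref{eq:wall}, with coefficients of modulus $|c_e|\mu_e/U$, and of the terms $U^{-2}(\mu_e^2-\mu^2)\langle v,\varphi\mathbf 1_{C_e}\rangle$.

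The next lemma will supply the hypothesis of \eqref{eq:vanish}.

\begin{lemma}\label{lem:phases}
For each $j$ there is $c>0$ with the following property. Let $L\geqslant1/c$, and let $a_i,t_i\in\R$ satisfy $L\dist(a_i,\Z)\geqslant1/c$ for $1\leqslant i\leqslant j$. Then a proportion at least $c$ of the pairs $(n,u)\in([L,2L]\cap\Z)\times[-1,1]$ satisfy $\dist(na_i+ut_i,\Z)\geqslant c$ for all $i$.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $c\to0$. Along a subsequence, for each $i$, either $a_i=a_i^*+O(1/L)$ modulo one with a fixed rational $a_i^*\notin\Z$, or $L\dist(ha_i,\Z)\to\infty$ for every integer $h\neq0$. Restrict $n$ to be congruent to $1$ modulo the common denominator of the $a_i^*$. Along a further subsequence, the law of $na_i$ in $\R/\Z$ tends either to a law without atoms or to the point mass at $a_i^*$. The law of $ut_i$ tends either to a law without atoms or to the point mass at $0$. Hence no limiting law of $na_i+ut_i$ has an atom at $0$, a contradiction.
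\end{proof}

\subsection{Surfaces close to a parabolic one}

A surface $Z_0$ is \emph{parabolic} if it decomposes into horizontal cylinders whose moduli (height divided by circumference) are commensurable. Its \emph{walls} are the components of the union of its horizontal saddle connections. Fix a horizontal cylinder $C_0$ of greatest circumference. Fix also a finite set $\mathcal G$ of closed paths in the walls which generates the first homology of each wall.

\begin{proposition}\label{prop:parabolic}
Let $Z$ lie within $K^{-1}$ of $Z_0$ in period coordinates. Suppose that on $Z$ the core of $C_0$ has holonomy $(\ell_0,0)$, and that each $\gamma\in\mathcal G$ satisfies
\begin{equation}\label{eq:alt}
\hol\gamma\in\Z(\ell_0,0)\qquad\text{or}\qquad\dist(x_\gamma/\ell_0,\Z)\geqslant U^{-4}.
\end{equation}
Then $Z$ has an effective horizontal channel, with constants depending on $Z_0$.
\end{proposition}

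\begin{proof}
The horizontal cylinders and saddle connections of $Z_0$ persist on $Z$. The channel consists of those cylinders whose core has holonomy exactly $(\ell_0,0)$ on $Z$. On $Z_0$ they have equal circumferences, hence commensurable heights. So we can choose $\mu\approx U$ and admissible $\mu_e=\mu(1+O(K^{-1}))$.

Call a wall \emph{open} if all its closed paths have holonomy in $\Z(\ell_0,0)$ on $Z$. We claim that the channel has more cylinders than there are open walls. Let $P$ lie on an open wall. Its angle is at least $4\pi$, so at least two half-planes lie above $P$. Each belongs to a cylinder whose bottom is a closed path in this wall. Because $C_0$ is longest, that path has holonomy $(\ell_0,0)$. The two cylinders are distinct, since otherwise the bottom would split at $P$ into two shorter closed paths. Thus every open wall carries the bottoms of two cylinders of the channel. As the channel is nonempty, the claim follows.

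Take $d=\delta^2$, which is much larger than $K^{-1}$. By \eqref{eq:slide}, the functionals $\Phi_P$ on a given wall are unimodular multiples of one another, modulo $O_d(1)$. Each wall which is not open contains a path $\gamma\in\mathcal G$ satisfying the second alternative in \eqref{eq:alt}. For $\xi=2\pi n/\ell$ we have
\begin{equation}\label{eq:holonomy}
\alpha\cdot\hol\gamma=-2\pi n\,x_\gamma/\ell_0+\beta y_\gamma/U ,
\end{equation}
and $n$ ranges over $[L,2L]$ with $L\approx KU^4$. By Lemma \ref{lem:phases} and \eqref{eq:vanish}, for a proportion $\gtrsim1$ of the indices we have $\Phi_P=O_d(1)$ on all these walls.

For such an index, \eqref{eq:wall} shows that $\Theta$ is, modulo $O_d(1)$, a combination of one functional for each open wall. The coefficients are linear in $(\overline{c_e})$. By the claim, some nonzero choice of $(c_e)$ makes them all vanish. The resulting mode is screened by \eqref{eq:choices}.
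\end{proof}

\begin{remark}\label{rmk:lattice}
Suppose that $X$ is a \emph{lattice surface}, meaning that the derivatives of its affine automorphisms form a lattice in $SL_2(\R)$. By Veech's theorem \cite{Vee1}, every direction containing a cylinder is parabolic, and there are finitely many such directions up to affine automorphisms. Let $Z$ contain a horizontal cylinder of circumference and height $\approx1$. Its walls and heights then come from a finite list, up to rescaling the two axes by factors $\approx1$. Hence \eqref{eq:alt} holds, and the proof above applies with $Z_0=Z$ and constants depending only on $X$. $\diamond$
\end{remark}

\subsection{Surfaces with one cone point}

\begin{proposition}\label{prop:one}
Suppose that $\Sigma=\{P\}$ and that $Z$ has a horizontal cylinder $C$ of circumference and height $\approx1$. Then there is an effective channel whose slope on $Z$ is $O(1)$.
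\end{proposition}

\begin{proof}
Let $d=\delta^2$. On each of the $2g-1$ half-planes to the left of $P$, call the segment $\{x=-2c_1,\ |y|<4d\}$ a \emph{gate}. Follow each of the $2g-1$ rightward horizontal rays from $P$ until it first meets a gate. Before that, it does not return within vertical distance $4d$ of $P$.

The strips of half-width $2d$ about these rays are embedded and disjoint. Indeed, an overlap would give a vertical segment shorter than $4d$ between two points of the rays. Sliding it backwards until one end reached $P$ would show that the other end had already crossed a gate. By comparing areas, each ray has length $O(1/d)$. Completing the $i$th ray from its gate to $P$ gives a closed path $\gamma_i$ to which \eqref{eq:vanish} applies. Its holonomy $(x_i,y_i)$ satisfies $1\lesssim x_i\lesssim1/d$ and $|y_i|<4d$.

Suppose first that some $|y_i|\geqslant d^8$. The quantity $\beta/U$ ranges over an interval of length at least $K=d^{-15}$. So by \eqref{eq:holonomy} and \eqref{eq:vanish}, $\Phi_P=O_d(1)$ for a proportion $\gtrsim1$ of the indices. By \eqref{eq:wall}, the single cylinder $C$, with $\mu=\pi/w$, is an effective channel.

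Suppose now that all $|y_i|<d^8$. Distinct rays then enter distinct gates. Passing above $P$ leads from each gate to an outgoing ray, and so we obtain a permutation of the rays. Each cycle of the permutation gives a closed geodesic of slope $O(d^8)$, running at height $d+O(d^8)$ above its rays. These geodesics are disjoint. Every component of their complement contains $P$. Otherwise, by Gauss--Bonnet, it would be a flat annulus lying just below one of the geodesics, whereas the component just below each geodesic contains $P$. The complement is thus connected, and there are at most $g$ geodesics.

Since $g<2g-1$, some cycle contains two rays. Its geodesic lies in a cylinder $C'$ with circumference $1\lesssim\ell_0\lesssim1/d$ and height at least $d$. Replace $\theta$ by the direction of $C'$. The new horizontal rays stay within $O(d^7)$ of the old ones, so \eqref{eq:vanish} applies to the paths $\gamma_i$ with $d^6$ in place of $d$. For a ray of our cycle, $\dist(x_i/\ell_0,\Z)\gtrsim d$. Lemma \ref{lem:phases} now gives $\Phi_P=O_{d^6}(1)$ for a proportion $\gtrsim1$ of the indices. For the channel $C'$ with $\mu=\pi/w$, the coefficients of the boundary integrals in $\Theta$ are $O(d^{-3/2})$. Hence $\Theta=O_{d^6}(d^{-5/2})$, which is the second choice in \eqref{eq:choices}.
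\end{proof}

\section{Construction of the wave packets}\label{sec:packets}

We fix a group $G$ as in Section \ref{sec:ts}, possibly trivial, and a character $\epsilon\colon G\to\{\pm1\}$. The constant $S_p$ refers to functions on $X$ which transform by $\epsilon$. Let
\begin{equation}\label{eq:scales}
Q\geqslant K^4,\qquad\kappa=KQ^3,\qquad T\geqslant\kappa^3,\qquad U=QT,
\end{equation}
so that $N=KU^3=\kappa T^3$.

\begin{proposition}\label{prop:packet}
Suppose that $Y=X(\theta,T)$ has $\sys Y\gtrsim1$ and a gap of size $\kappa^3$. Suppose also that there are at least $Q^{9/10}$ effective channels whose slopes on $Y$ are $O(1)$ and $Q^{-1}$-separated. Then, for $K$ large,
\[
S_p\big(CN,KN^{-2/3}\big)\gtrsim K^{1/(240p)},
\]
with constants independent of $K$, $Q$, and $T$.
\end{proposition}

The proof occupies this section. The coordinates $(x,y)$ are now those of $Y$, so that
\begin{equation}\label{eq:DeltaA}
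\Delta_A=T^{-2}(D_x+A_x)^2+T^2(D_y+A_y)^2 .
\end{equation}
We discard the $O(1)$ channels whose slope is within $Q^{-1}$ of that of the axis of a reflection in $G$. Of the rest we keep $\lfloor Q^{3/4}\rfloor$ channels whose values of $\mu$ agree within a factor of two. Let $\eta$ be the largest of their values of $\delta^{1/2}\mu^2$. Then $T^2\leqslant\eta\leqslant\kappa^2T^2$.

\subsection{Choice of the potential}

Consider the constant forms $A$ in the box
\begin{equation}\label{eq:box}
|A_x|\leqslant\kappa T^4,\qquad|A_y|\leqslant\kappa .
\end{equation}
The orthonormal coordinates $(s,r)$ of a channel of slope $\sigma$ satisfy
\begin{equation}\label{eq:dsdr}
ds=T(dx+\sigma T^{-4}dy)\cos\vartheta,\qquad dr=T^{-1}(dy-\sigma\,dx)\cos\vartheta .
\end{equation}
Hence, for a small $c>0$, the rectangle $|A_s|\leqslant cN$, $|A_r|\leqslant\kappa T/2$ lies in the box and fills a proportion $\gtrsim1$ of it.

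Apply Proposition \ref{prop:average}, \eqref{eq:Pk}, and Chebyshev's inequality to the screened modes. Then average over $\xi$, over the channels, and over the box. We obtain one potential $A$ and $\gtrsim Q^{3/4}$ channels with the following property. In each of them, for a proportion $\gtrsim1$ of the $\xi\in[N,2N]\cap\frac{2\pi}\ell\Z$, there is a mode $\varphi_\xi$ of index $(\xi,A_r)$ such that $\xi+A_s\approx N$ and
\begin{equation}\label{eq:stationary}
\big\|\mathbf 1(|\Delta_A-E_\xi|>\eta)\varphi_\xi\big\|\lesssim\delta^{1/2},\qquad E_\xi=(\xi+A_s)^2+\mu^2 .
\end{equation}
Let $\mathcal F$ be the family of all these modes. Each of the channels contributes $\gtrsim NU$ of them.

We claim that
\begin{equation}\label{eq:bessel}
\sum_{\varphi\in\mathcal F}|\langle v,\varphi\rangle|^2\leqslant2\|v\|^2 .
\end{equation}
The modes of one channel are orthonormal. On their span, $D_s+A_s$ is diagonal with eigenvalues $\approx N$, and $\|(D_r+A_r)f\|\lesssim\mu\|f\|$. Let $f,f'$ belong to the spans of two channels at an angle $\phi\gtrsim Q^{-1}T^{-2}$. Write $f=(D_s+A_s)f_1$. The operator $\sin\phi\,(D_s+A_s)$ is a bounded combination of the two transverse components of $D+A$, and these are symmetric. Hence
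\[
|\langle f,f'\rangle|\lesssim\frac{\mu}{N\phi}\|f\|\|f'\|\lesssim Q^{-1}\|f\|\|f'\| .
\]
There are at most $Q^{3/4}$ channels, so \eqref{eq:bessel} follows.

\subsection{An approximate gauge transformation}

\begin{lemma}\label{lem:gauge}
There is a Lipschitz map $e^{i\Psi}\colon X\to\mathbb S^1$ with $d\Psi=A+\lambda\,dx+\varpi$. Here $\lambda$ is a constant with $|\lambda|\lesssim\kappa^{-2}T^4$, and $\varpi$ is a smooth closed form vanishing near $\Sigma$, with $\|\varpi\|_{C^1(Y)}\lesssim\kappa^{-2}$.
\end{lemma}

\begin{proof}
Every nonzero integral class satisfies $\dist(\int_\gamma A,2\pi\Z)\lesssim\kappa^{-2}|\gamma|$. This is trivial if $|\gamma|>\kappa^3$. Otherwise \eqref{eq:gap} and \eqref{eq:box} give $|\int_\gamma A|\leqslant\kappa\,m(\gamma)\leqslant\kappa^{-2}$.

By Mahler's theorem \cite[Chapter VIII]{Cas}, the lattice $H_1(Y;\Z)$ has a basis $\gamma_i$ whose dual basis $\gamma_i^*$ satisfies $|\gamma_i|\,|\gamma_i^*|_*\lesssim1$, where $|\cdot|_*$ is the norm dual to $|\cdot|$. Round the coefficients of $[A]$ in the basis $\gamma_i^*$ to multiples of $2\pi$. This changes $[A]$ by a class of dual norm $O(\kappa^{-2})$. Such a class is the sum of $\lambda[dx]$, with $|\lambda|\lesssim\kappa^{-2}T^4$, and a harmonic form of $L^2$ norm $O(\kappa^{-2})$. From the harmonic form subtract, near each cone point, the differential of a cutoff times a local primitive. Interior estimates give the required bound for the resulting form $\varpi$.
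\end{proof}

Put $\Lambda_\xi=\xi T\cos\vartheta$ and
\[
E'(\xi)=E_\xi+T^{-2}\lambda(2\Lambda_\xi+2A_x+\lambda).
\]
For each channel, $E'$ is a monic quadratic polynomial in $\xi$.

\begin{lemma}\label{lem:transfer}
In one of the channels, a proportion $\gtrsim1$ of the $\xi\in[N,2N]\cap\frac{2\pi}\ell\Z$ satisfy
\begin{equation}\label{eq:evolution}
\big\|(e^{it\Delta}-e^{itE'(\xi)})e^{i\Psi}\varphi_\xi\big\|\lesssim\delta^{1/2}+|t|\eta\qquad\text{for all }t .
\end{equation}
\end{lemma}

\begin{proof}
Fix $\Lambda\in\kappa\Z$, and consider the modes in $\mathcal F$ with $\Lambda\leqslant\Lambda_\xi<\Lambda+\kappa$. There are $O(T^4)$ relevant values of $\Lambda$, all of size $O(\kappa T^4)$. Let $D'=(D_x-\Lambda,D_y)$. By \eqref{eq:mode} and \eqref{eq:dsdr}, these modes satisfy $\|D'\varphi\|\lesssim\kappa$. Since $E_\xi=\|(D+A)\varphi_\xi\|^2+O(\mu^2)$, formula \eqref{eq:DeltaA} shows that their energies lie in an interval of length $O(\kappa^2T^2)$. Divide it into intervals of length $\eta$. In this way $\mathcal F$ is partitioned into
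\[
O(T^4\kappa^2T^2/\eta)=O(N^2/\eta)
\]
blocks.

Let $\kappa_1=K\kappa\leqslant Q^4$. Let $\chi$ be a cutoff at scale $1/\kappa_1$ on $Y$, equal to $0$ within $2/\kappa_1$ of $\Sigma$ and to $1$ beyond $3/\kappa_1$. Let $\varrho\geqslant0$ be a bump function of integral one on the unit disc. Define $B=\chi J$, where
\[
Jv(z)=\int\kappa_1^2\varrho(\kappa_1z')\,e^{i\Lambda x'}v(z-z')\,dz' .
\]
Then $\|B\|\leqslant1$, the range of $B$ lies in $C_c^\infty(X\setminus\Sigma)$, and $\|D'Bv\|\lesssim\kappa_1\|v\|$. Our modes have $\|\varphi\|_{L^\infty}\lesssim K^{1/2}$, so
\begin{equation}\label{eq:Bphi}
\|B\varphi-\varphi\|\lesssim\kappa_1^{-1}\big(\|D'\varphi\|+\|\varphi\|_{L^\infty}\big)\lesssim K^{-1}.
\end{equation}
We have $e^{-i\Psi}\Delta e^{i\Psi}=\Delta_{A+\lambda dx+\varpi}$. Expanding \eqref{eq:DeltaA} and using Lemma \ref{lem:gauge}, we find
\begin{equation}\label{eq:compare}
\big\|\big(e^{-i\Psi}\Delta e^{i\Psi}-E'(\xi)\big)Bv-(\Delta_A-E_\xi)Bv\big\|\lesssim T^2\|v\| .
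\end{equation}

Away from $\Sigma$, the convolution $J$ commutes with $\Delta_A$. So on the domain of $\Delta_A$ we have $\Delta_AB=B\Delta_A+T^2F$, where $F=T^{-2}[\Delta_A,\chi]J$. The function $Fv$ is supported in annuli of radius $O(1/\kappa_1)$ about $\Sigma$, and $\|(D')^jFv\|\lesssim_j\kappa_1^{2+j}\|v\|$ for all $j$. After rescaling the annuli, $\kappa_1^{-2}e^{-i\Lambda x}F$ is therefore bounded into $H^j_0$ of a fixed two-dimensional domain. Its $n$th singular value is thus $O_j(n^{-j/2})$. Taking $j=100$, we obtain a subspace $\mathcal K\subset L^2(X)$ of codimension at most $Q^{1/4}$ on which $\|Fv\|\leqslant\|v\|$.

Fix a block. Let $V$ be the spectral subspace of $\Delta_A$ for its energy interval, enlarged by $\eta$ on each side. The orthogonal complement of $V\cap\mathcal K$ in $V$ has dimension at most $Q^{1/4}$. By \eqref{eq:bessel}, at most $2Q^{1/4}/\delta$ modes have a projection onto it of norm exceeding $\delta^{1/2}$. Discard the modes of the block which do. The total number discarded is
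\[
\lesssim Q^{1/4}\delta^{-1}N^2/\eta\lesssim Q^{1/4}\delta^{-3/2}K\,NU\leqslant K^{-1/2}Q^{3/4}NU .
\]
Hence some channel keeps at least half of its modes.

Let $\varphi_\xi$ be a remaining mode, and let $\psi$ be its projection onto $V\cap\mathcal K$. By \eqref{eq:stationary} and \eqref{eq:Bphi}, $\|B\psi-\varphi_\xi\|\lesssim\delta^{1/2}$. Moreover $\|(\Delta_A-E_\xi)B\psi\|\lesssim\eta+T^2\lesssim\eta$. By \eqref{eq:compare}, $\|(\Delta-E'(\xi))e^{i\Psi}B\psi\|\lesssim\eta$. Duhamel's formula now gives \eqref{eq:evolution}.
\end{proof}

\subsection{Superposition}

We work in the channel of Lemma \ref{lem:transfer} and set
\[
\tau=\delta^{-1/4}\mu^{-2}\leqslant KN^{-2/3}.
\]
Each mode has $|c_e|^2\gtrsim\mu/\ell$ for some $e$. By the pigeonhole principle, there are a cylinder $C_e$ and a set $I$ of $\gtrsim\ell\tau^{-1/2}$ frequencies which satisfy this inequality and \eqref{eq:evolution}, and which lie in one interval $[\xi_0,\xi_0+\tau^{-1/2}]$. Multiplying the modes by constants of modulus one, we arrange that $c_e>0$. Define
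\[
\tilde u(t)=|I|^{-1/2}\sum_{\xi\in I}e^{itE'(\xi)-i\xi s_0}\,e^{i\Psi}\varphi_\xi,\qquad f=\tilde u(0).
\]
Then $\|\tilde u(t)\|=1$. By Parseval's identity and \eqref{eq:evolution}, for $0\leqslant t\leqslant\tau$ the mean of $\|e^{it\Delta}f-\tilde u(t)\|^2$ over $s_0\in\R/\ell\Z$ is $O(\delta^{1/2})$. We can therefore fix $s_0$ so that
\begin{equation}\label{eq:close}
\|e^{it\Delta}f-\tilde u(t)\|\lesssim\delta^{1/4}\qquad\text{for at least half of the }t\in[0,\tau/2].
\end{equation}

Let $R_t\subset C_e$ be the rectangle $|s-s_0+t\,\partial_\xi E'(\xi_0)|\leqslant\tau^{1/2}/2$. Its area is $\approx\tau^{1/2}/\mu$. On $R_t$, for $t\leqslant\tau/2$, the phases $\xi(s-s_0)+tE'(\xi)$ differ by at most one from their value at $\xi_0$. Thus
\[
|\tilde u(t)|^2\gtrsim\mu\tau^{-1/2}\sin^2(\mu_er)\qquad\text{on }R_t .
\]
Let $h_t$ be $\tilde u(t)\mathbf 1_{C_e}$ times a smooth cutoff in $s$ adapted to $R_t$. Then $h_t\in H^1(X)$, $\|h_t\|\leqslant1$, and $\langle\tilde u(t),h_t\rangle\gtrsim1$.

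It remains to impose the symmetry. Put $\Xi=(\xi_0+A_s)\,ds+\lambda\,dx$. In the metric of $X$, both $v=\tilde u(t)$ and $v=h_t$ satisfy $\|(D-\Xi)v\|\lesssim\mu$. The covector $\Xi$ has length $\approx N$, and its direction is within $O(\kappa^{-3}T^{-2})$ of that of the channel. By our choice of channels, $|\Xi-\iota^*\Xi|\gtrsim NQ^{-1}T^{-2}\geqslant Q\mu$ for every $\iota\in G$ other than the identity. The symmetry of $D$ then gives $|\langle\tilde u(t)\circ\iota,h_t\rangle|\lesssim Q^{-1}$.

Hence $f^\sharp=\sum_{\iota\in G}\epsilon(\iota)f\circ\iota$ satisfies $|\langle e^{it\Delta}f^\sharp,h_t\rangle|\gtrsim1$ at the times in \eqref{eq:close}. Since $\|f^\sharp\|\lesssim1$ and $\|Df^\sharp\|\lesssim N$, this remains true when we replace $f^\sharp$ by $\mathbf 1_{[0,C^2N^2]}(\Delta)f^\sharp$ with $C$ large. H\"older's inequality gives $\|h_t\|_{L^{q'}}\leqslant|R_t|^{1/p}$, and so
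\[
\|e^{it\Delta}f^\sharp\|_{L^p([0,\tau];L^q)}\gtrsim\big(\tau/|R_t|\big)^{1/p}\approx\big(\mu\tau^{1/2}\big)^{1/p}=\delta^{-1/(8p)}=K^{1/(240p)} .
\]
This proves Proposition \ref{prop:packet}. \qed

\section{Strichartz estimates}\label{sec:strichartz}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $X$ be a translation surface of genus $g\geqslant2$. Let $\Delta$ be its Laplacian, or the Dirichlet or Neumann Laplacian of a rational polygon with unfolding $X$. Let $2<p<\infty$.
\begin{enumerate}
\item[(i)] If $\omega(N)\to\infty$, then $S_p(N,\omega(N)N^{-2/3})$ is unbounded as $N\to\infty$.
\item[(ii)] Suppose that $X$ is a lattice surface or has only one cone point. For each $\varepsilon>0$ there is $s=s(g,\varepsilon)>0$ such that $S_p(N,N^{\varepsilon-2/3})\geqslant N^{s/p}$ for arbitrarily large $N$.
\end{enumerate}
\end{theorem}

\begin{proof}
By scaling we may assume that $X$ has area one. We begin with (ii). Take $Y$, $T$, and $H$ from Lemma \ref{lem:gap}, and set $K=H^{\min(\varepsilon,1/39)}$ and $Q=K^4$. Then $\kappa^3=K^{39}\leqslant H\leqslant T$. Lemma \ref{lem:cyl}(b) gives $\gtrsim Q$ slopes separated by $2Q^{-1}$. By Remark \ref{rmk:lattice} or Proposition \ref{prop:one}, each is within $O(Q^{-2})$ of the slope of an effective channel. So Proposition \ref{prop:packet} applies. Since $H^3\leqslant N\leqslant H^{3a+1}$, the number $K$ is at most $N^{\varepsilon/3}$ and at least a fixed positive power of $N$. This proves (ii).

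For (i) we use the theorems of Eskin, Mirzakhani, and Mohammadi \cite[Theorems 2.1 and 2.6]{EMM}. They state that the closure $\mathcal M$ of the $SL_2(\R)$-orbit of $X$ is, up to scaling, locally a finite union of complex linear subspaces in period coordinates. It is the support of an ergodic probability measure $\nu$ in the Lebesgue class. If $X'\in\mathcal M$ has dense orbit, then the arcs $\theta\mapsto X'(\theta,T)$, over any fixed interval of directions, equidistribute to $\nu$ on average in $\log T$.

First, $\mathcal M$ contains a parabolic surface $Z_0$; the argument is that of Wright \cite{Wri}. By Smillie and Weiss \cite{SW}, every orbit closure contains a surface which decomposes into horizontal cylinders. Let $V$ be the smallest rational subspace containing its vector of moduli. By Kronecker's theorem, the closure of its horocycle orbit contains, for each $(t_e)\in V$, the surface obtained by twisting the cylinders by the fractions $t_e$ of their circumferences. By complex linearity, we may also add any small vector of $V$ to the vector of moduli. We can thereby make the moduli rational.

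Next, fix a $\nu$-typical $Y_0\in\mathcal M$. Its orbit is dense, and for each integral class $\gamma$, either $x_\gamma\neq0$ on $Y_0$ or $\hol\gamma$ vanishes on a neighborhood of $Y_0$ in $\mathcal M$. Here we use that $\mathcal M$ is invariant under rotations. The surfaces $Z_0$ and $Y_0$ determine all our constants.

Fix a large $K$ and a small constant $c$. Apply equidistribution to $Y_0$, over a short interval of directions about the horizontal. It gives arbitrarily large $Q$ and a set of slopes $\sigma\in[0,1]$, of measure bounded below independently of $Q$, for which $Y_0$ with the coordinates $(x/Q,Q(y-\sigma x))$ lies within $c/K$ of $Z_0$. Fix such a $Q\geqslant K^4$, large enough that this set contains $Q^{9/10}$ slopes separated by $2Q^{-1}$.

Equidistribution for $X$ gives surfaces $Y=X(\theta,T)\to Y_0$ with $T\to\infty$. When $T$ is large, every integral class with $\|\gamma\|\leqslant\kappa^3$ on $Y$ satisfies
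\begin{equation}\label{eq:strict}
\hol\gamma=0\qquad\text{or}\qquad T^4|x_\gamma|>\kappa^3 .
\end{equation}
In particular, $Y$ has a gap of size $\kappa^3$. By \eqref{eq:shear}, after changing each of our slopes by $O(Q^{-2}/K)$, the surface $Z=X(\theta_\sigma,QT)$ lies within $K^{-1}$ of $Z_0$ and $C_0$ is horizontal on it.

Let $\gamma\in\mathcal G$, and let $j$ be the integer nearest to $x_\gamma/\ell_0$ on $Z$. The class $\gamma-j[C_0]$ has norm $O(1)$ on $Z$, and so norm $O(Q)$ on $Y$. By \eqref{eq:strict} and \eqref{eq:shear}, either its holonomy vanishes, or its horizontal holonomy on $Z$ has modulus $\gtrsim Q^3\kappa^3U^{-4}$. This gives \eqref{eq:alt}.

Propositions \ref{prop:parabolic} and \ref{prop:packet} now yield $S_p(CN,KN^{-2/3})\gtrsim K^{1/(240p)}$ for arbitrarily large $N$. As $K$ is arbitrary, (i) follows.
\end{proof}

Regular polygons \cite{Vee2} and polygons tiled edge to edge by equal squares \cite{GJ} unfold to lattice surfaces. An L-shaped domain unfolds to a surface with one cone point, of angle $6\pi$. Part (ii) therefore covers the examples listed in the introduction.

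\begin{corollary}
Let $\Omega$ be a rational polygon, with either boundary condition. Then $S_4(N,N^{-0.63})$ is bounded if and only if $\Omega$ is integrable. If $\Omega$ unfolds to a lattice surface, then Bourgain's estimate \eqref{eq:bourgain} holds if and only if $\Omega$ is integrable.
\end{corollary}

\begin{proof}
In view of Theorem \ref{thm:main} and \cite{BD}, it remains to bound $S_4(N,\tau)$, with $\tau=N^{-0.63}$, on a flat torus. Let $\Gamma$ be the dual lattice. The Fourier coefficient of $(e^{it\Delta}f)^2$ at $\zeta\in\Gamma$ is
\[
e^{it|\zeta|^2/2}\sum_{\xi\in\Gamma}\hat f(\xi)\hat f(\zeta-\xi)\,e^{2it|\xi-\zeta/2|^2}.
\]
By almost orthogonality in $t$ and the Cauchy--Schwarz inequality,
\[
S_4(N,\tau)^4\lesssim\tau\sup_{\zeta\in\Gamma,\ E\lesssim N^2}\#\{\xi\in\Gamma\;;\;E\leqslant|\xi-\zeta/2|^2\leqslant E+\tau^{-1}\}.
\]
By Huxley's theorem \cite{Hux}, the lattice point count in a fixed ellipse dilated by $R$ differs from the area by $O(R^{131/208+\varepsilon})$. Since $131/208<0.63$, the count above is $O(\tau^{-1})$.
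\end{proof}

\begin{remark}
In the setting of Theorem \ref{thm:main}(ii), the cubic Schr\"odinger equation has no flow map which is $C^3$ at the origin of $H^\sigma$, the domain of $(1+\Delta)^{\sigma/2}$, when $\sigma>0$ is small. Indeed, as in \cite{BGT2}, pairing the third derivative of such a map with the linear solution would give $S_4(N,1)^4\lesssim N^{3\sigma}$. On a flat torus, by contrast, the flow map is smooth for every $\sigma>0$. $\diamond$
\end{remark}

\begin{thebibliography}{BFHM}

\bibitem[BMW]{BMW} D. Baskin, J. L. Marzuola, and J. Wunsch, \emph{Strichartz estimates on exterior polygonal domains}, arXiv:1211.1211.

\bibitem[BFHM]{BFHM} M. D. Blair, G. A. Ford, S. Herr, and J. L. Marzuola, \emph{Strichartz estimates for the Schr\"odinger equation on polygonal domains}, J. Geom. Anal. \textbf{22} (2012); arXiv:1003.0666.

\bibitem[Bog]{Bog} E. Bogomolny, \emph{Formation of superscar waves in plane polygonal billiards}, arXiv:1902.02334.

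\bibitem[BS]{BS} E. Bogomolny and C. Schmit, \emph{Structure of wave functions of pseudointegrable billiards}, Phys. Rev. Lett. \textbf{92} (2004).

\bibitem[Bou]{Bou} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I}, Geom. Funct. Anal. \textbf{3} (1993).

\bibitem[BD]{BD} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. \textbf{182} (2015).

\bibitem[BGT1]{BGT1} N. Burq, P. G\'erard, and N. Tzvetkov, \emph{Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math. \textbf{126} (2004).

\bibitem[BGT2]{BGT2} N. Burq, P. G\'erard, and N. Tzvetkov, \emph{Bilinear eigenfunction estimates and the nonlinear Schr\"odinger equation on surfaces}, Invent. Math. \textbf{159} (2005).

\bibitem[Cas]{Cas} J. W. S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.

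\bibitem[EM]{EM} A. Eskin and H. Masur, \emph{Asymptotic formulas on flat surfaces}, Ergodic Theory Dynam. Systems \textbf{21} (2001).

\bibitem[EMM]{EMM} A. Eskin, M. Mirzakhani, and A. Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $SL(2,\R)$ action on moduli space}, Ann. of Math. \textbf{182} (2015).

\bibitem[For]{For} G. A. Ford, \emph{The fundamental solution and Strichartz estimates for the Schr\"odinger equation on flat euclidean cones}, Comm. Math. Phys. \textbf{299} (2010).

\bibitem[GJ]{GJ} E. Gutkin and C. Judge, \emph{Affine mappings of translation surfaces: geometry and arithmetic}, Duke Math. J. \textbf{103} (2000).

\bibitem[HK]{HK} S. Herr and B. Kwak, \emph{Strichartz estimates and global well-posedness of the cubic NLS on $\mathbb T^2$}, Forum Math. Pi \textbf{12} (2024).

\bibitem[Hux]{Hux} M. N. Huxley, \emph{Exponential sums and lattice points III}, Proc. London Math. Soc. \textbf{87} (2003).

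\bibitem[Iva]{Iva} O. Ivanovici, \emph{Counterexamples to Strichartz estimates for the wave equation in domains}, Math. Ann. \textbf{347} (2010).

\bibitem[Kat]{Kat} T. Kato, \emph{Wave operators and similarity for some non-selfadjoint operators}, Math. Ann. \textbf{162} (1966).

\bibitem[Mas]{Mas} H. Masur, \emph{The growth rate of trajectories of a quadratic differential}, Ergodic Theory Dynam. Systems \textbf{10} (1990).

\bibitem[Qui]{Qui} C. Quinn, \emph{Lossless Strichartz estimates on rectangular tori over short time intervals}, arXiv:2601.09895.

\bibitem[SW]{SW} J. Smillie and B. Weiss, \emph{Minimal sets for flows on moduli space}, Israel J. Math. \textbf{142} (2004).

\bibitem[Vee1]{Vee1} W. A. Veech, \emph{Teichm\"uller curves in moduli space, Eisenstein series and an application to triangular billiards}, Invent. Math. \textbf{97} (1989).

\bibitem[Vee2]{Vee2} W. A. Veech, \emph{The billiard in a regular polygon}, Geom. Funct. Anal. \textbf{2} (1992).

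\bibitem[Vor]{Vor} Y. Vorobets, \emph{Periodic geodesics on translation surfaces}, arXiv:math/0307249.

\bibitem[Wri]{Wri} A. Wright, \emph{Cylinder deformations in orbit closures of translation surfaces}, Geom. Topol. \textbf{19} (2015).

\end{thebibliography}

\end{document}
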